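\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\Fq{\mathbb{F}_q}
\newcommand\PP{\mathbb{P}}
\newcommand\M{\mathcal{M}}
\newcommand\LL{\mathcal{L}}
\newcommand\Sing{\mathfrak{S}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Infinite sumsets of irreducible polynomials]{Prime pairs in progressions and infinite sumsets of irreducible polynomials}
\author{Claude}
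\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a sufficiently large power of an odd prime. We prove that there is an infinite set $B\subseteq\Fq[t]$ such that $b+b'$ is irreducible for all $b,b'\in B$. For these $q$, this establishes, in a stronger form, the function field analogue of the conjecture of Kra, Moreira, Richter, and Robertson that the primes contain the sum of two infinite sets. We also find an infinite set of irreducible polynomials with $bb'+1$ irreducible for all distinct members $b,b'$. Infinite sumsets of primes were previously obtained only by assuming the prime $k$-tuples conjecture for every $k$. We show that information on pairs is enough, over $\Z$ as well as over $\Fq[t]$: it suffices that prime pairs have some positive level of distribution. Over $\Fq[t]$ we prove this hypothesis, building on work of Sawin and Shusterman.
\end{abstract}

\maketitle

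\section{Introduction}

Erd\H{o}s conjectured that every set of natural numbers of positive density contains the sum of two infinite sets. This was proved by Moreira, Richter, and Robertson \cite{MRR}. The following stronger statement is due to Kra, Moreira, Richter, and Robertson \cite{KMRR-BBt} in the integers and to Charamaras and Mountakis \cite{CM} in general.

\begin{theorem}\label{thm:dense}
Let $\Gamma$ be a countably infinite abelian group with $[\Gamma:2\Gamma]<\infty$. If $A\subseteq\Gamma$ has positive upper Banach density, then there are an infinite set $B\subseteq\Gamma$ and $s\in\Gamma$ with $b+b'+s\in A$ for all distinct $b,b'\in B$.
\end{theorem}

Theorem~\ref{thm:dense} has since been extended to any bounded number of summands, in \cite{KMRR-FS} for the integers and by Ackelsberg, Jamneshan, and Shalom \cite{AJS} for abelian groups. As with arithmetic progressions, the natural next problem is to pass from dense sets to the primes.

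\begin{conjecture}[{\cite[Conjecture 4.1]{KMRR-survey}; see also \cite[Problem 3]{Ruzsa}}]\label{conj}
There are infinite sets $B,C\subseteq\N$ such that every element of $B+C$ is prime.
\end{conjecture}

Our first result proves the analogue of this conjecture in $\Fq[t]$. One may even take $B=C$, with no shift and with the diagonal included.

\begin{maintheorem}\label{thm:sums}
There is an absolute constant $C_*$ with the following property. Let $q$ be a power of an odd prime $p$ with $q>C_*p^2$. Then there is an infinite set $B\subseteq\Fq[t]$ of monic irreducible polynomials of distinct degrees such that $b+b'$ is irreducible for all $b,b'\in B$.
\end{maintheorem}

Odd characteristic is necessary, since otherwise $b+b=0$. Splitting $B$ into two infinite sets $B_1,B_2$ gives a sumset $B_1+B_2$ of monic irreducible polynomials. There is also a multiplicative version.

\begin{maintheorem}\label{thm:products}
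For $q$ as in Theorem~\ref{thm:sums}, there is an infinite set $B\subseteq\Fq[t]$ of monic irreducible polynomials such that $bb'+1$ is irreducible for all distinct $b,b'\in B$.
\end{maintheorem}

We do not prove Conjecture~\ref{conj} itself. We reduce it to a statement about pairs of primes, namely the Hardy--Littlewood asymptotic for two linear forms, on average over progressions whose modulus is at most some fixed small power of the length of summation. When this statement holds we say that \emph{prime pairs have a positive level of distribution} (Definition~\ref{def:level}).

\begin{maintheorem}\label{thm:integers}
Suppose that prime pairs have a positive level of distribution in $\Z$. Then there is an infinite set $B\subseteq\N$ such that $b+b'+1$ is prime for all $b,b'\in B$. In particular, Conjecture~\ref{conj} holds.
\end{maintheorem}

All three theorems follow from one result on bilinear patterns, Theorem~\ref{thm:pattern}.

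\subsection*{Overview of previous work}
Granville \cite{Granville} obtained the conclusion of Theorem~\ref{thm:integers} from the prime $k$-tuples conjecture. His construction adds one element to $B$ at a time, so it needs that conjecture for all $k$. Balog \cite{Balog} proved unconditionally that arbitrarily large finite sets $B$ exist.

The infinite problem is of a different nature from the finite one, since a set containing an infinite sumset has bounded gaps infinitely often. In particular, no transference principle can deduce it from Theorem~\ref{thm:dense}: some sets of primes of relative density one contain no infinite sumset \cite[Remark 1.4]{TZ}. Maynard's theorem \cite{Maynard} gives a sumset $B+C$ of primes with $B$ infinite and $C$ of any finite size. The strongest unconditional result is that of Tao and Ziegler \cite{TZ}, who found increasing sequences $(b_i)$ and $(c_j)$ with $b_i+c_j$ prime whenever $i<j$. Their argument gives no control of the sums with $i>j$.

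In $\Fq[t]$, Maynard's theorem was proved in \cite{CHLPT}. Sawin and Shusterman \cite{SS} proved the twin prime asymptotic when $q$ is a large power of an odd prime. To our knowledge, there is no $q$ for which the prime $k$-tuples conjecture is known in $\Fq[t]$, so Granville's argument is not available there either.

\subsection*{Discussion of main results}
Let $R$ be $\Z$ or $\Fq[t]$. We call an element of $R$ \emph{positive} if it is a positive integer or a monic polynomial, and primes are always taken to be positive. The norm of $f\ne0$ is $|f|=\#(R/fR)$. A \emph{linear form} is a polynomial $Ax+E$ with $A,E\in R$ and $A$ positive. Two linear forms are \emph{independent} if they are not proportional.

The sieve of Maynard and Tao makes several of a given collection of linear forms prime, but it does not let us say which. This is why it cannot simply replace the $k$-tuples conjecture in Granville's construction. We use the following substitute.

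\begin{maintheorem}\label{thm:blocks}
Suppose that prime pairs have a positive level of distribution in $R$. Then there are integers $k_1,k_2,\ldots\geq1$ with the following property. Let $L_0$ be a linear form and, for $j\geq1$, let $\LL_j$ be a block of $k_j$ linear forms. Assume that the forms in the resulting infinite list are pairwise independent, and that for each prime $\pi$ we are given a residue $v_\pi$ at which none of them vanishes modulo $\pi$.

Then there are forms $L_j\in\LL_j$ and positive elements $f_1,f_2,\ldots\in R$ with $|f_n|\to\infty$ such that, for every $n$,
\[
L_0(f_n),L_1(f_n),\ldots,L_n(f_n)\text{ are prime}
\]
and $f_n\equiv v_\pi\pmod\pi$ for all $|\pi|\leq n$.
\end{maintheorem}

The important feature is that no block is missed. Second moment arguments for blocks in the Maynard--Tao sieve go back to Banks, Freiberg, and Maynard \cite{BFM}; see also \cite{Merikoski}. They use upper bounds for prime pairs and reach only a fraction of the blocks, as does \cite{TZ}, from which we take the tensor product of sieve weights with summable levels. McGrath \cite{McGrath} showed for sums of two squares that an asymptotic formula for pairs allows one to reach every block. The proof of Theorem~\ref{thm:blocks} follows this idea.

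To obtain a full sumset, we choose the blocks in a self-referential way. For every finite set $E\subseteq R$ that can be extended by infinitely many elements, we reserve in advance one block made from such extensions. Theorem~\ref{thm:blocks} selects one element of each block. Every finite subset $E$ of the selection has infinitely many extensions, namely the $f_n$. So a block was reserved for $E$, and the selection itself contains an extension of $E$. The construction can therefore be continued forever inside the selection.

It remains to verify the hypothesis in function fields.

\begin{maintheorem}\label{thm:level}
For $q$ as in Theorem~\ref{thm:sums}, prime pairs have a positive level of distribution in $\Fq[t]$.
\end{maintheorem}

This extends the twin prime theorem of \cite{SS} to general pairs of linear forms and to progressions with large modulus. The deep input, which overcomes the parity obstruction, is their bound for correlations of the M\"obius function. It covers all but one of the nontrivial ranges in a divisor decomposition. As in \cite{SS}, which builds on Fouvry and Michel \cite{FM}, the last range is treated with Kloosterman sums. We give a short argument for it that uses an additional average over the modulus.

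\medskip

Two problems are left open in $\Fq[t]$.

\begin{question}
Do the irreducible polynomials contain a sum of three infinite sets?
\end{question}

Our argument would need two primes with a prescribed difference in each block, and the weights used here produce only one.

\begin{question}
Does Theorem~\ref{thm:sums} hold for every odd $q$?
\end{question}

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} fixes notation and states the results that we quote. Section~\ref{sec:pairs} proves Theorem~\ref{thm:level}, and Section~\ref{sec:blocks} proves Theorem~\ref{thm:blocks}. These two sections are independent of each other. Section~\ref{sec:patterns} contains the combinatorial construction and the proofs of Theorems~\ref{thm:sums}, \ref{thm:products}, and~\ref{thm:integers}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation for the two rings}
Divisors and moduli are positive, and $\pi$ denotes a prime of $R$. We write $\mu$, $\varphi$, and $\tau$ for the M\"obius, Euler, and divisor functions. In both rings $\tau(f)\ll_\eps|f|^\eps$. Implied constants may always depend on $R$.

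If $R=\Z$, we let $X$ be a positive integer and put $I_X=(X,2X]\cap\Z$ and $\kappa=1$. If $R=\Fq[t]$, we let $X=q^n$, we let $I_X=\M_n$ be the set of monic polynomials of degree $n$, and we put $\kappa=1/\log q$. In both cases $\#I_X=X$, and
\begin{equation}\label{eq:zeta}
\zeta(1+s)\coloneqq\prod_\pi\bigl(1-|\pi|^{-1-s}\bigr)^{-1}\sim\frac{\kappa}{s}
\qquad(s\to0,\ \operatorname{Re}s>0).
\end{equation}
Let $\vartheta(f)=\kappa\log|f|$ if $f$ is prime, and $\vartheta(f)=0$ otherwise.

\subsection{Levels of distribution}
Let $r\in\{1,2\}$, and let $L_i(x)=A_ix+E_i$, $1\leq i\leq r$, be linear forms, independent if $r=2$. Put $D=A_1$ if $r=1$, and $D=A_1A_2(A_1E_2-A_2E_1)$ if $r=2$. A residue class $a\bmod m$ is \emph{adapted} to these forms if $m$ is squarefree, every prime factor of $D$ divides $m$, and each $L_i(a)$ is coprime to $m$. The corresponding singular series is
\[
\Sing_r(m)=\prod_{\pi\mid m}\Bigl(1-\frac1{|\pi|}\Bigr)^{-r}
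\prod_{\pi\nmid m}\Bigl(1-\frac r{|\pi|}\Bigr)\Bigl(1-\frac1{|\pi|}\Bigr)^{-r}.
\]
Consider the statement that, for every $N>0$,
\begin{equation}\label{eq:level}
\sum_{|m|\leq X^\theta}\ \max_{a\bmod m\text{ adapted}}
\Biggl|\sum_{\substack{f\in I_X\\ f\equiv a\ (m)}}\prod_{i=1}^r\vartheta(L_i(f))-\Sing_r(m)\frac X{|m|}\Biggr|
\ll\frac{X}{(\log X)^N}.
\end{equation}
Here an empty maximum is zero, and the implied constant may depend on $N$, $\theta$, and the forms. For $r=1$ and $\theta<1/2$, \eqref{eq:level} follows from the Bombieri--Vinogradov theorem if $R=\Z$, and from Weil's Riemann hypothesis for Dirichlet $L$-functions if $R=\Fq[t]$.

\begin{definition}\label{def:level}
Prime pairs have a \emph{positive level of distribution} in $R$ if there is $\theta\in(0,1/2)$ such that \eqref{eq:level} holds with $r=2$ for every pair of independent linear forms.
\end{definition}

\subsection{Kloosterman sums}
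For the rest of this section $R=\Fq[t]$ with $q$ odd. Fix a nontrivial additive character of $\Fq$. For $z\in\Fq((1/t))$, let $\psi(z)$ be its value at the coefficient of $t^{-1}$ in $z$. In an expression $\psi(b\bar x/c)$, the bar denotes an inverse modulo $c$. For $l\geq0$ and $z\in R$, orthogonality gives
\begin{equation}\label{eq:completion}
\#\{g\in R:\deg g<l,\ g\equiv z\ (c)\}=\frac{q^l}{|c|}\sum_{\deg y<\deg c-l}\psi(yz/c).
\end{equation}
The term $y=0$ is always included.

We use the Weil bound
\begin{equation}\label{eq:weil}
\Biggl|\sum_{\substack{x\bmod c\\(x,c)=1}}\psi\Bigl(\frac{yx+b\bar x}{c}\Bigr)\Biggr|
\leq\tau(c)\,|(y,b,c)|^{1/2}|c|^{1/2}.
\end{equation}
For prime $c$ this is \cite{Weil}. It extends to all $c$ in the same way as for odd integer moduli; see \cite{Bagshaw}.

\begin{lemma}\label{lem:incomplete}
For monic $c$ of positive degree, $b,x_0\in R$, and $l\geq0$,
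\[
\Biggl|\sum_{\substack{\deg(x-x_0)<l\\(x,c)=1}}\psi(b\bar x/c)\Biggr|
\leq\tau(c)^2|c|^{1/2}+\frac{q^l|(b,c)|}{|c|}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:completion}, the left side is at most $q^l/|c|$ times the sum of the left side of \eqref{eq:weil} over $\deg y<\deg c-l$. The term $y=0$ is a Ramanujan sum, of absolute value at most $|(b,c)|$. For the other terms use \eqref{eq:weil} and
\[
\sum_{y\neq0}|(y,c)|^{1/2}\leq\sum_{d\mid c}|d|^{1/2}\frac{|c|}{q^l|d|}\leq\tau(c)\frac{|c|}{q^l}.\qedhere
\]
\end{proof}

\subsection{Correlations of the M\"obius function}
We need the following special case of a theorem of Sawin and Shusterman.

\begin{theorem}[{\cite[Theorem 4.5]{SS}}]\label{thm:SS}
For every $\eps>0$ there is $C(\eps)$ such that, for every power $q>C(\eps)p^2$ of an odd prime $p$, there is $\beta>0$ with the following property. Let $r\in\{1,2\}$ and $\ell\geq1$. For $1\le i\le r$, let $a_i,M_i$ be coprime monic polynomials of degree at most $\ell/\eps$, and suppose that the fractions $a_i/M_i$ are distinct. Then
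\[
\sum_{g\in\M_\ell}\prod_{i=1}^r\mu(a_i+gM_i)\ll_{\eps,q}q^{(1-\beta)\ell}.
\]
\end{theorem}

\section{Prime pairs in arithmetic progressions}\label{sec:pairs}

In this section $R=\Fq[t]$ with $q$ odd. The von Mangoldt function is
\begin{equation}\label{eq:mangoldt}
\Lambda(f)=-\sum_{d\mid f}\mu(d)\deg d.
\end{equation}
We prove Theorem~\ref{thm:level} in a form that holds for each individual modulus.

\begin{theorem}\label{thm:pairs}
There are absolute constants $\delta,C_*>0$ such that, for every power $q>C_*p^2$ of an odd prime $p$, there is $\eta\in(0,1/2)$ with the following property. Let $L_1,L_2$ be independent linear forms. Then, uniformly over adapted classes $a\bmod m$ with $\deg m\leq\delta n/2$,
\begin{equation}\label{eq:pairs}
\sum_{\substack{f\in\M_n\\ f\equiv a\ (m)}}\Lambda(L_1(f))\Lambda(L_2(f))
=\Sing_2(m)\frac{q^n}{|m|}+O_{L_1,L_2}\bigl(q^{(1-\eta)n}\bigr).
\end{equation}
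\end{theorem}

\begin{proof}[Proof that Theorem~\ref{thm:pairs} implies Theorem~\ref{thm:level}]
The functions $\Lambda$ and $\vartheta$ differ only on proper prime powers, which contribute $O(n^2q^{n/2})$ to \eqref{eq:pairs}. There are $O(X^\theta)$ moduli in \eqref{eq:level}, so we may take $\theta=\min(\delta,\eta)/2$.
\end{proof}

The next two subsections prepare the proof of Theorem~\ref{thm:pairs}.

\subsection{The M\"obius function against Kloosterman fractions}

\begin{lemma}\label{lem:bilinear}
There is an absolute constant $C_0$ with the following property. Let $0<\delta<1/100$, and let $i,j$ be integers with $|i-n/2|,|j-n/2|\leq\delta n$. Let $k\neq0$ and let $m$ be monic, both of degree at most $3\delta n$. Then for every Dirichlet character $\chi$ modulo $m$,
\[
\sum_{\substack{c\in\M_j\\(c,m)=1}}\Biggl|\sum_{\substack{d\in\M_i\\(d,c)=1}}\mu(d)\chi(d)\,\psi\Bigl(\frac{k\,\overline{md}}{c}\Bigr)\Biggr|
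\ll_\delta q^{(23/24+C_0\delta)n}.
\]
\end{lemma}

\begin{proof}
We may assume that $n$ is large. Put $Y=q^{n/2}$. Write $U\lesssim V$ if $U\ll_\delta q^{C\delta n}V$ for an absolute constant $C$. This notation absorbs powers of $n$, $|m|$, and $|k|$, as well as divisor functions. We must prove the bound $\lesssim Y^{2-1/12}$.

Let $\mu_1$ be the restriction of $\mu$ to polynomials of degree at most $i/6$, and let $\mu_2=\mu-\mu_1$. Vaughan's identity reads
\[
\mu=2\mu_1-(\mu_1*\mu_1)*1+\mu_2*(\mu_2*1).
\]
The first term vanishes on $\M_i$.

In the second term we have $d=rs$, where $\deg r\leq i/3$ and the variable $s\in\M_{i-\deg r}$ carries only the coefficient $\chi(s)$. Fix $c$, $r$, and the class of $s$ modulo $m$. Then $s=s_0+mg$ with $\deg g<i-\deg r-\deg m$, and the phase is
\[
\psi\Bigl(k\,\overline{m^2r}\cdot\overline{(s_0\bar m+g)}\big/c\Bigr).
\]
By Lemma~\ref{lem:incomplete}, the sum over $g$ is $\lesssim Y^{1/2}$. So the second term contributes $\lesssim Y\cdot Y^{1/3}\cdot Y^{1/2}=Y^{2-1/6}$.

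In the third term we have $d=rs$, where both factors have degree greater than $i/6$ and carry coefficients bounded by $\tau$. Fix the two degrees, and name the factors so that $\deg s\leq\deg r$. Then $S=|s|$ satisfies $Y^{1/6}\lesssim S\lesssim Y^{1/2}$. Call the resulting contribution $T$. The Cauchy--Schwarz inequality in $(c,r)$ gives
\[
T^2\lesssim\frac{Y^2}{S}\sum_r\sum_{s,s'}
\Biggl|\sum_{\substack{c\in\M_j\\(c,u)=1}}\psi\Bigl(\frac{b\bar u}{c}\Bigr)\Biggr|,
\qquad u=mrss',\quad b=k(s'-s).
\]
For $s=s'$ the inner sum is $\lesssim Y$. For $s\neq s'$ we use the reciprocity law
\[
\frac{\bar u}{c}+\frac{\bar c}{u}\equiv\frac1{uc}\pmod R.
\]
Since $\deg b\leq\deg(uc)-2$, we have $\psi(b/(uc))=1$, and therefore $\psi(b\bar u/c)=\psi(-b\bar c/u)$. Now $YS\lesssim|u|\lesssim YS$ and $|(b,u)|\leq|b|\lesssim S$. Lemma~\ref{lem:incomplete}, with modulus $u$, bounds the inner sum by $\lesssim(YS)^{1/2}$. Hence
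\[
T^2\lesssim\frac{Y^2}{S}\cdot\frac YS\bigl(SY+S^2(YS)^{1/2}\bigr)
=\frac{Y^4}{S}+Y^{7/2}S^{1/2}\lesssim Y^{4-1/6}.\qedhere
\]
\end{proof}

\subsection{The main term}
For squarefree $m$ put
\[
c_{ij}=\sum_{d_1\in\M_i,\ d_2\in\M_j}\frac{\mu(d_1)\mu(d_2)}{|d_1d_2|},
\]
where the sum is restricted to pairs for which $d_1,d_2,m$ are pairwise coprime.

\begin{lemma}\label{lem:main-term}
We have $c_{ij}\ll|m|\,q^{-(i+j)/4}$ and $\sum_{i,j\geq0}ij\,c_{ij}=\Sing_2(m)$.
\end{lemma}

\begin{proof}
Write $x_\pi=x^{\deg\pi}/|\pi|$ and $y_\pi=y^{\deg\pi}/|\pi|$. Since $\prod_\pi(1-x_\pi)=1-x$, we have
\[
\sum_{i,j}c_{ij}x^iy^j=\prod_{\pi\nmid m}(1-x_\pi-y_\pi)=(1-x)(1-y)H(x,y),
\]
where
\[
H(x,y)=\prod_{\pi\mid m}\frac1{(1-x_\pi)(1-y_\pi)}
\prod_{\pi\nmid m}\Bigl(1-\frac{x_\pi y_\pi}{(1-x_\pi)(1-y_\pi)}\Bigr).
\]
The function $H$ is holomorphic for $|x|,|y|<q^{1/2}$. For $|x|,|y|\leq q^{1/4}$, the second product is $O(1)$ and the first is $O(|m|)$. Cauchy's estimate gives the bound for $c_{ij}$. Applying $\partial_x\partial_y$ at $(1,1)$ gives $\sum ij\,c_{ij}=H(1,1)=\Sing_2(m)$.
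\end{proof}

\subsection{Proof of Theorem~\ref{thm:pairs}}
Fix $\delta\in(0,1/100)$ with $(C_0+1)\delta\leq1/48$. Let $C_*=C(\delta/6)$, and let $\beta$ be the corresponding exponent in Theorem~\ref{thm:SS}. We may assume that $n$ is large in terms of the forms $L_i(x)=A_ix+E_i$. Put $h=A_1E_2-A_2E_1$, so that
\begin{equation}\label{eq:resultant}
A_1L_2(f)=A_2L_1(f)+h.
\end{equation}
Because $a\bmod m$ is adapted, $L_1(f)$, $L_2(f)$, and $m$ are pairwise coprime whenever $f\equiv a\pmod m$. Also, any polynomial coprime to $m$ is coprime to $A_1A_2$.

By \eqref{eq:mangoldt}, the left side of \eqref{eq:pairs} equals $\sum_{i,j}ij\,S_{ij}$, where $i,j\leq n+O(1)$ and
\[
S_{ij}=\sum_{\substack{f\in\M_n\\ f\equiv a\ (m)}}\
\sum_{\substack{d_1e_1=L_1(f)\\ \deg d_1=i}}\
\sum_{\substack{d_2e_2=L_2(f)\\ \deg d_2=j}}\mu(d_1)\mu(d_2).
\]
If $i+j\leq(1-\delta)n$, then $\deg(md_1d_2)\leq n$, and the Chinese remainder theorem gives $S_{ij}=c_{ij}q^n/|m|$ exactly. By Lemma~\ref{lem:main-term}, these terms contribute
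\[
\Sing_2(m)\frac{q^n}{|m|}+O(q^{4n/5}).
\]
It remains to show that
\begin{equation}\label{eq:goal}
S_{ij}\ll q^{(1-\beta\delta/3)n}+q^{47n/48}\qquad\text{when }i+j>(1-\delta)n.
\end{equation}
There are three cases.

\smallskip
\noindent\emph{Case 1: $i+j\geq(1+\delta)n$.}
Fix the cofactors $e_1,e_2$. We may assume that $e_1,e_2,m$ are pairwise coprime. Then $f$ runs over a single class modulo $me_1e_2$, and
\[
\ell\coloneqq n-\deg(me_1e_2)\geq\delta n-\deg m-O(1)\geq\delta n/3.
\]
Choose $f_0\in\M_{n-1}$ in this class. Then $f=f_0+gme_1e_2$ with $g$ running over $\M_\ell$, and
\[
d_1=\frac{L_1(f_0)}{e_1}+g\,A_1me_2,\qquad
d_2=\frac{L_2(f_0)}{e_2}+g\,A_2me_1.
\]
In each expression the two coefficients are monic and coprime, and they have degree at most $2n\leq6\ell/\delta$. The two ratios of coefficients are
\[
\frac{f_0+E_1/A_1}{me_1e_2}\qquad\text{and}\qquad\frac{f_0+E_2/A_2}{me_1e_2},
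\]
which are distinct. By Theorem~\ref{thm:SS}, the sum over $g$ is $O(q^{(1-\beta)\ell})$. There are at most $q^{n-\ell}$ pairs $(e_1,e_2)$, so \eqref{eq:goal} holds.

\smallskip
\noindent\emph{Case 2: $|i-j|\geq\delta n$.}
By symmetry assume $i\geq j+\delta n$. Fix $e_1$ and $d_2$, with $e_1,d_2,m$ pairwise coprime. Then $\ell\coloneqq n-\deg(me_1d_2)\geq\delta n/3$. As in Case~1 we have $f=f_0+gme_1d_2$ with $g\in\M_\ell$, and
\[
d_1=\frac{L_1(f_0)}{e_1}+g\,A_1md_2.
\]
Theorem~\ref{thm:SS} with $r=1$ gives \eqref{eq:goal} in the same way.

\smallskip
\noindent\emph{Case 3: $|i+j-n|<\delta n$ and $|i-j|<\delta n$.}
Now $|i-n/2|<\delta n$ and $|j-n/2|<\delta n$. Put
\[
m_1=A_1m,\qquad m_2=A_1A_2m,\qquad l=n-i-\deg m.
\]
Fix $d_1,d_2$ with $d_1,d_2,m$ pairwise coprime. We count the possible $f$ by counting the cofactors $e_1$.

The condition $f\equiv a\pmod m$ says that $d_1e_1\equiv L_1(a)\pmod{m_1}$. Thus $e_1=e_0+m_1g$ with $\deg g<l$, where $e_0$ can be chosen to depend only on the class of $d_1$ modulo $m_2$. By \eqref{eq:resultant}, the condition $d_2\mid L_2(f)$ becomes
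\[
g\equiv-e_0\overline{m_1}-h\,\overline{m_2d_1}\pmod{d_2}.
\]
By \eqref{eq:completion}, the number of solutions is
\[
q^{l-j}\sum_{\deg y<j-l}\psi\Bigl(-\frac{ye_0\overline{m_1}}{d_2}\Bigr)\,
\psi\Bigl(-\frac{yh\,\overline{m_2d_1}}{d_2}\Bigr).
\]

The term $y=0$ contributes $c_{ij}q^n/|m|\ll q^{4n/5}$ to $S_{ij}$. There are fewer than $q^{j-l}$ other values of $y$, and they have degree less than $3\delta n/2$. For each of them, split $d_1$ into classes modulo $m_2$. The first factor $\psi(\cdot)$ does not depend on $d_1$ within a class. Detect the class by averaging over Dirichlet characters modulo $m_2$, and apply Lemma~\ref{lem:bilinear} with $k=-yh$ and modulus $m_2$. The total contribution of the terms $y\neq0$ is
\[
\ll|m_2|\,q^{(23/24+C_0\delta)n}\leq q^{47n/48}.
\]
This proves \eqref{eq:goal}, and with it Theorem~\ref{thm:pairs}.\qed

\section{Proof of Theorem~\ref{thm:blocks}}\label{sec:blocks}

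Here $R$ is either of the two rings, and $\theta$ is as in Definition~\ref{def:level}. We construct a probability measure on $I_X$ under which every block is very likely to produce a prime.

\subsection{Defining a measure}
Fix a finite set $\LL$ of $K$ pairwise independent linear forms, and residues $v_\pi$ at which none of them vanishes. All asymptotics are as $X\to\infty$ with these data fixed. Put
\[
W=\prod_{|\pi|\leq\log\log\log X}\pi,\qquad \Delta=\frac{|W|}{\varphi(W)\,\kappa\log X}.
\]
Then $|W|\leq(\log\log X)^{O(1)}$. Let $\Omega_X$ be the set of $f\in I_X$ with $f\equiv v_\pi\pmod\pi$ for all $\pi\mid W$.

A \emph{test function of width $\sigma$} on $[0,\infty)^\LL$ is a finite sum
\[
F(u)=\sum_\alpha\prod_{L\in\LL}F_{\alpha,L}(u_L),
\]
where the $F_{\alpha,L}\colon[0,\infty)\to\mathbb R$ are smooth and compactly supported, and
\[
\sum_{L\in\LL}\max\operatorname{supp}F_{\alpha,L}\leq\sigma\qquad\text{for each }\alpha.
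\]
Put $G_{\alpha,L}(u)=\int_u^\infty F_{\alpha,L}$, and define the sieve weight
\[
\nu(f)=\Biggl(\sum_\alpha\prod_{L\in\LL}\ \sum_{d\mid L(f)}\mu(d)\,G_{\alpha,L}\Bigl(\frac{\log|d|}{\log X}\Bigr)\Biggr)^2.
\]
For $S\subseteq\LL$ let
\[
J_S(F)=\int\Bigl(\int F(u)\prod_{L\in S}du_L\Bigr)^2\prod_{L\notin S}du_L.
\]
In particular, $J_\emptyset(F)=\|F\|_2^2$.

\begin{proposition}\label{prop:moments}
Let $F$ be a test function of width $\theta/3$, and let $S\subseteq\LL$ have at most two elements. Then
\[
\frac{|W|}{X}\sum_{\substack{f\in\Omega_X\\ L(f)\text{ prime for all }L\in S}}\nu(f)=\bigl(J_S(F)+o(1)\bigr)\Delta^K.
\]
\end{proposition}

For $R=\Z$ and $\#S\leq1$, this is the calculation in \cite[\S4]{Polymath}. We follow the same method.

\begin{proof}
Put $r=\#S$ and $\LL'=\LL\setminus S$. If $L(f)$ is prime, the divisor sum attached to $L$ equals $G_{\alpha,L}(0)$. Since $\nu\geq0$, we may replace the condition that $L(f)$ is prime by the weight $\vartheta(L(f))/(\kappa\log X)$, at the cost of a factor $1+o(1)$.

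Expand the square and fix indices $\alpha,\alpha'$. Write $G_L=G_{\alpha,L}$ and $\widetilde G_L=G_{\alpha',L}$. We obtain a sum over divisors $d_L,d_L'$ for $L\in\LL'$. For large $X$, every prime dividing a leading coefficient, or the resultant of two of the forms, divides $W$. So only tuples for which the least common multiples $[d_L,d_L']$ are pairwise coprime and coprime to $W$ contribute. For such a tuple, $f$ runs over one class modulo $Wz$, where
\[
z=\prod_{L\in\LL'}[d_L,d_L'],\qquad |Wz|\leq|W|X^{2\theta/3}\leq X^\theta.
\]
If $r\geq1$, this class is adapted to the forms in $S$.

Put $\Sing_0=1$ and $\varphi_r(z)=\prod_{\pi\mid z}(|\pi|-r)$. The expected value of the weighted sum over this class is
\[
\Sing_r(Wz)\frac{X}{|Wz|}=\Sing_r(W)\frac{X}{|W|\,\varphi_r(z)}.
\]
For $r=0$ the error is $O(1)$ per tuple. For $r\geq1$ it is trivially $O(X(\log X)^{O(1)}/|Wz|)$, and each $z$ arises from at most $\tau(z)^{O(1)}$ tuples. The Cauchy--Schwarz inequality and \eqref{eq:level} therefore show that the total error is $O(X/(\log X)^N)$ for every $N$. Moreover,
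\[
\frac{\Sing_r(W)}{(\kappa\log X)^r}=(1+o(1))\Delta^r.
\]
It is now enough to prove that the sum over contributing tuples satisfies
\begin{multline}\label{eq:selberg}
\sum_{(d_L,d_L')}\frac1{\varphi_r(z)}\prod_{L\in\LL'}\mu(d_L)\mu(d_L')\,
G_L\Bigl(\frac{\log|d_L|}{\log X}\Bigr)\widetilde G_L\Bigl(\frac{\log|d_L'|}{\log X}\Bigr)\\
=\Bigl(\prod_{L\in\LL'}\int_0^\infty F_{\alpha,L}F_{\alpha',L}+o(1)\Bigr)\Delta^{K-r}.
\end{multline}
Indeed, multiplying the product of integrals by $\prod_{L\in S}G_L(0)\widetilde G_L(0)$ and summing over $\alpha,\alpha'$ gives $J_S(F)$.

Extend $e^uG_L(u)$ to a smooth compactly supported function on $\mathbb R$. Fourier inversion gives
\[
G_L(u)=\int_{\mathbb R}e^{-(1+i\xi)u}g_L(\xi)\,d\xi\qquad(u\geq0)
\]
with $g_L$ rapidly decreasing. Define $\widetilde g_L$ similarly. Put
\[
s_L=\frac{1+i\xi_L}{\log X},\qquad s_L'=\frac{1+i\xi_L'}{\log X}.
\]
The left side of \eqref{eq:selberg} is the integral, against $\prod_Lg_L(\xi_L)\widetilde g_L(\xi_L')$, of the Euler product
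\[
\mathcal E=\prod_{\pi\nmid W}\Bigl(1-\frac1{|\pi|-r}\sum_{L\in\LL'}\bigl(|\pi|^{-s_L}+|\pi|^{-s_L'}-|\pi|^{-s_L-s_L'}\bigr)\Bigr).
\]
We always have $\mathcal E\ll(\log X)^{O(1)}$. By rapid decay, we may restrict to $|\xi_L|,|\xi_L'|\leq\sqrt{\log X}$.

Let $\zeta_W$ be $\zeta$ without the Euler factors at primes dividing $W$. In the restricted range, \eqref{eq:zeta} gives $\zeta_W(1+s)=(1+o(1))\kappa\varphi(W)/(|W|s)$ uniformly for $s\in\{s_L,s_L',s_L+s_L'\}$. Comparing Euler factors, and using $\sum_{\pi\nmid W}|\pi|^{-2}=o(1)$, we get
\begin{align*}
\mathcal E&=(1+o(1))\prod_{L\in\LL'}\frac{\zeta_W(1+s_L+s_L')}{\zeta_W(1+s_L)\zeta_W(1+s_L')}\\
&=(1+o(1))\,\Delta^{K-r}\prod_{L\in\LL'}\frac{(1+i\xi_L)(1+i\xi_L')}{2+i\xi_L+i\xi_L'}.
\end{align*}
Finally,
\[
\iint\frac{(1+i\xi)(1+i\xi')}{2+i\xi+i\xi'}g_L(\xi)\widetilde g_L(\xi')\,d\xi\,d\xi'
=\int_0^\infty G_L'(u)\widetilde G_L'(u)\,du,
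\]
and the right side is $\int_0^\infty F_{\alpha,L}F_{\alpha',L}$. This proves \eqref{eq:selberg}.
\end{proof}

Suppose that $J_\emptyset(F)=1$, and let $\PP_X$ be the probability measure on $\Omega_X$ proportional to $\nu$. It is defined for large $X$, and Proposition~\ref{prop:moments} says that
\begin{equation}\label{eq:probabilities}
\PP_X\bigl(L(f)\text{ is prime for all }L\in S\bigr)\longrightarrow J_S(F)\qquad(\#S\leq2).
\end{equation}

\subsection{Test functions of small variance}
For a function $F$ of $k$ variables and $M>0$, put
\[
V(F,M)=J_\emptyset(F)-\frac2M\sum_{i=1}^kJ_{\{i\}}(F)+\frac1{M^2}\sum_{i,i'=1}^kJ_{\{i,i'\}}(F).
\]

\begin{lemma}\label{lem:variance}
For all $\eps,\sigma\in(0,1)$ there are $k\geq1$, $M>0$, and a test function $F$ of width $\sigma$ in $k$ variables such that $J_\emptyset(F)=1$ and $V(F,M)<\eps$.
\end{lemma}

\begin{proof}
We use a version of Maynard's choice \cite{Maynard}. Put $b=\sigma/4$ and $\eta=\eps/10$. For small $a\in(0,b)$, let $\lambda=\log(b/a)$ and $c=(1/a-1/b)^{-1/2}$. Let $\gamma(u)=c/u$ on $[a,b]$, and $\gamma(u)=0$ elsewhere. Then
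\[
\int\gamma^2=1,\qquad\int\gamma=c\lambda,\qquad\int u\gamma(u)^2\,du=c^2\lambda.
\]
Put
\[
k=\Bigl\lfloor\frac{\eta b}{c^2\lambda}\Bigr\rfloor,\qquad M=kc^2\lambda^2.
\]
As $a\to0$ we have $k\to\infty$ and $M\sim\eta b\lambda\to\infty$. Fix $a$ so small that $M\geq1/\eta$, and let
\[
F_*(u)=\mathbf 1_{u_1+\cdots+u_k\leq2b}\prod_{i=1}^k\gamma(u_i).
\]

Regard $u_1,\ldots,u_k$ as independent random variables with density $\gamma^2$. Their sum has mean at most $\eta b$, so by Markov's inequality it is at most $b$ with probability at least $1-\eta$. If the variables other than $u_i$ have sum at most $b$, the cutoff in $F_*$ does not restrict $u_i$. This gives the lower bounds in
\[
1-\eta\leq J_\emptyset(F_*)\leq1,\qquad
(1-\eta)\frac Mk\leq J_{\{i\}}(F_*)\leq\frac Mk,\qquad
J_{\{i,i'\}}(F_*)\leq\frac{M^2}{k^2}\quad(i\neq i').
\]
The upper bounds follow by dropping the cutoff. Hence
\[
V(F_*,M)\leq1-2(1-\eta)+1+\frac1M\leq3\eta<\eps J_\emptyset(F_*).
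\]

Approximate $F_*$ in $L^2$ by a linear combination of indicator functions of small boxes that meet its support, and then smooth each factor. This shows that $F_*$ is an $L^2$ limit of test functions of width $4b=\sigma$. Each $J_S$ is continuous on $L^2([0,1]^k)$, so some test function $F$ of width $\sigma$ satisfies $V(F,M)<\eps J_\emptyset(F)$. Rescale it so that $J_\emptyset(F)=1$.
\end{proof}

\subsection{Reaching every block}
Fix a test function $F_0\geq0$ of one variable, of width $\theta/6$, with $\int F_0^2=1$. Put $\rho=(\int F_0)^2\in(0,1)$. For $j\geq1$, let $k_j$, $M_j$, and $F_j$ be given by Lemma~\ref{lem:variance} with
\[
\eps=2^{-j-1}\rho,\qquad\sigma=2^{-j}\theta/6.
\]
These choices depend only on $\theta$.

Now let $L_0$, $(\LL_j)$, and $(v_\pi)$ be as in Theorem~\ref{thm:blocks}. Fix $n$, and take
\[
\LL=\{L_0\}\cup\LL_1\cup\cdots\cup\LL_n,\qquad F=F_0\otimes F_1\otimes\cdots\otimes F_n,
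\]
where the variables of $F_j$ are indexed by $\LL_j$. Then $F$ is a test function of width $\theta/3$. It satisfies $J_\emptyset(F)=1$, $J_{\{L_0\}}(F)=\rho$, and $J_S(F)=J_S(F_j)$ for $S\subseteq\LL_j$.

Let $N_j(f)$ be the number of $L\in\LL_j$ for which $L(f)$ is prime. By \eqref{eq:probabilities},
\[
\PP_X(N_j=0)\leq\int\Bigl(1-\frac{N_j}{M_j}\Bigr)^2d\PP_X\longrightarrow V(F_j,M_j)<2^{-j-1}\rho.
\]
On the other hand, the probability that $L_0(f)$ is prime tends to $\rho$. So for all large $X$ there is $f\in\Omega_X$ such that $L_0(f)$ is prime and $N_j(f)\geq1$ for every $1\le j\leq n$.

For each $n$ we have thus found a positive element $f^{(n)}$ and forms $L_j^{(n)}\in\LL_j$, $1\le j\leq n$, such that $|f^{(n)}|\geq n$, $f^{(n)}\equiv v_\pi\pmod\pi$ for $|\pi|\leq n$, and
\[
L_0(f^{(n)}),\ L_1^{(n)}(f^{(n)}),\ \ldots,\ L_n^{(n)}(f^{(n)})
\]
are prime. The blocks are finite. A diagonal argument gives forms $L_j\in\LL_j$ and integers $n_1<n_2<\cdots$ with $L_j^{(n_i)}=L_j$ whenever $j\leq i$. The sequence $f_i=f^{(n_i)}$ has the required properties.\qed

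\section{Proofs of Theorems~\ref{thm:sums}, \ref{thm:products}, and~\ref{thm:integers}}\label{sec:patterns}

A polynomial $P\in R[x]$ has \emph{no fixed prime divisor} if no prime divides all of its values on $R$.

\begin{theorem}\label{thm:pattern}
Suppose that prime pairs have a positive level of distribution in $R$. Let $L_0$ be a linear form, and let
\[
Q(x,y)=U(x)y+V(x).
\]
Here $U,V\in R[x]$ are coprime over the fraction field of $R$, they are not both constant, and the leading coefficient of $U$ is positive. Assume that $L_0(x)Q(x,x)$ has no fixed prime divisor. Then there are positive elements $b_1,b_2,\ldots\in R$ of strictly increasing norm such that
\[
L_0(b_j)\text{ is prime for all }j,\qquad Q(b_i,b_j)\text{ is prime for all }i<j.
\]
\end{theorem}

\begin{proof}
For a finite set $E$ of positive elements, let
\[
N(E)=\{f\text{ positive}: L_0(f)\text{ is prime, and }Q(b,f)\text{ is prime for all }b\in E\}.
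\]
Let $E_1,E_2,\ldots$ list all finite sets of positive elements, including the empty set. Let $k_1,k_2,\ldots$ be as in Theorem~\ref{thm:blocks}, and put $P(x)=L_0(x)Q(x,x)$.

We record two consequences of the hypotheses on $Q$. First, $Q(b,\cdot)$ is a linear form for all positive $b$ of large norm. Since $V/U$ is not constant, this form is proportional to a given form for only finitely many $b$. Second, the ideal $(U,V)\subseteq R[x]$ contains a nonzero constant $D$. If $\pi\nmid D$, then $Q(b,\cdot)$ has at most one root modulo $\pi$, for every $b\in R$.

Choose integers $0=w_0<w_1<w_2<\cdots$ with
\[
w_j>|D|+\deg P+k_1+\cdots+k_j\qquad(j\geq1).
\]

\smallskip
\noindent\emph{Step 1: choosing the residues and the blocks.}
At stage $j\geq1$ we choose residues $v_\pi$ for $w_{j-1}<|\pi|\leq w_j$, and then a set $B_j$ of $k_j$ positive elements. The residues are required to satisfy
\begin{equation}\label{eq:residues}
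P(v_\pi)\not\equiv0,\qquad Q(b,v_\pi)\not\equiv0\pmod\pi\quad\text{for all }b\in B_1\cup\cdots\cup B_{j-1}.
\end{equation}
For $j=1$ this is possible because $P$ has no fixed prime divisor. For $j>1$ we have $\pi\nmid D$, so \eqref{eq:residues} excludes at most $\deg P+k_1+\cdots+k_{j-1}<|\pi|$ residues.

Let $C_j$ be the infinite set of positive $f$ with $f\equiv v_\pi\pmod\pi$ for all $|\pi|\leq w_j$. We choose $B_j\subseteq C_j$ subject to the following conditions.
\begin{itemize}
\item[(i)] The polynomials $L_0$ and $Q(b,\cdot)$, for $b$ in the disjoint union of $B_1,\ldots,B_j$, are pairwise independent linear forms.
\item[(ii)] Every element of $B_j$ has larger norm than every element of $E_j$.
\item[(iii)] If $N(E_j)\cap C_j$ is infinite, then $B_j\subseteq N(E_j)$.
\end{itemize}
The elements can be chosen one at a time, since (i) and (ii) exclude only finitely many candidates at each choice.

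Put $\LL_j=\{Q(b,\cdot):b\in B_j\}$. None of these forms vanishes at any $v_\pi$. Indeed, let $b\in B_j$. If $|\pi|\leq w_j$, then $b\equiv v_\pi$, so $Q(b,v_\pi)\equiv Q(v_\pi,v_\pi)\not\equiv0\pmod\pi$. If $|\pi|>w_j$, then $v_\pi$ was chosen at a later stage, and \eqref{eq:residues} applies. Also $L_0(v_\pi)\not\equiv0\pmod\pi$ for all $\pi$.

\smallskip
\noindent\emph{Step 2: the selection contains its own extensions.}
Theorem~\ref{thm:blocks} gives elements $\beta_j\in B_j$ and positive elements $f_n$ with $|f_n|\to\infty$. They have the property that $L_0(f_n)$ is prime, $Q(\beta_j,f_n)$ is prime for $j\leq n$, and $f_n\in C_j$ once $n\geq w_j$. Let
\[
T=\{\beta_j:j\geq1\}.
\]

Let $E$ be any finite subset of $T$, say $E=E_j$. For all large $n$ we have $f_n\in N(E)\cap C_j$, so this set is infinite. By (ii) and (iii), the element $\beta_j$ of $T$ lies in $N(E)$ and has larger norm than every element of $E$.

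Starting from $E=\emptyset$, we can therefore choose $b_1,b_2,\ldots\in T$ of strictly increasing norm with $b_j\in N(\{b_1,\ldots,b_{j-1}\})$ for every $j$. This is the required sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sums}]
By Theorem~\ref{thm:level}, we may apply Theorem~\ref{thm:pattern} in $\Fq[t]$ with $L_0(x)=x$ and $Q(x,y)=x+y$. The polynomial $2x^2$ has no fixed prime divisor, since its value at $1$ is a unit. We obtain monic irreducible polynomials $b_j$ of increasing degrees with $b_i+b_j$ irreducible for $i\neq j$. The diagonal sum $2b_j$ is irreducible because $2$ is a unit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:products}]
Argue in the same way with $L_0(x)=x$ and $Q(x,y)=xy+1$. The value of $x(x^2+1)$ at $1$ is again a unit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integers}]
Apply Theorem~\ref{thm:pattern} in $\Z$ with $L_0(x)=2x+1$ and $Q(x,y)=x+y+1$. The value of $(2x+1)^2$ at $0$ is $1$. The form $L_0$ accounts for the sums with $b=b'$.
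\end{proof}

\begin{thebibliography}{99}

\bibitem{AJS} E. Ackelsberg, A. Jamneshan, and O. Shalom, \emph{Unique ergodicity of systems of finite order and the density finite sums theorem in arbitrary abelian groups}, arXiv:2611.09333.

\bibitem{Bagshaw} C. Bagshaw, \emph{Bilinear forms with Kloosterman and Gauss sums in function fields}, Finite Fields Appl. \textbf{94} (2024).

\bibitem{Balog} A. Balog, \emph{Linear equations in primes}, Mathematika \textbf{39} (1992), 367--378.

\bibitem{BFM} W. D. Banks, T. Freiberg, and J. Maynard, \emph{On limit points of the sequence of normalized prime gaps}, Proc. Lond. Math. Soc. \textbf{113} (2016), 515--539.

\bibitem{CHLPT} A. Castillo, C. Hall, R. J. Lemke Oliver, P. Pollack, and L. Thompson, \emph{Bounded gaps between primes in number fields and function fields}, Proc. Amer. Math. Soc. \textbf{143} (2015), 2841--2856.

\bibitem{CM} D. Charamaras and A. Mountakis, \emph{Finding product sets in some classes of amenable groups}, Forum Math. Sigma \textbf{13} (2025).

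\bibitem{FM} \'E. Fouvry and P. Michel, \emph{Sur certaines sommes d'exponentielles sur les nombres premiers}, Ann. Sci. \'Ecole Norm. Sup. \textbf{31} (1998), 93--130.

\bibitem{Granville} A. Granville, \emph{A note on sums of primes}, Canad. Math. Bull. \textbf{33} (1990), 452--454.

\bibitem{KMRR-BBt} B. Kra, J. Moreira, F. K. Richter, and D. Robertson, \emph{A proof of Erd\H{o}s's $B+B+t$ conjecture}, Commun. Amer. Math. Soc. \textbf{4} (2024), 480--494.

\bibitem{KMRR-survey} B. Kra, J. Moreira, F. K. Richter, and D. Robertson, \emph{Problems on infinite sumset configurations in the integers and beyond}, arXiv:2311.06197.

\bibitem{KMRR-FS} B. Kra, J. Moreira, F. K. Richter, and D. Robertson, \emph{The density finite sums theorem}, arXiv:2504.06424.

\bibitem{Maynard} J. Maynard, \emph{Small gaps between primes}, Ann. of Math. \textbf{181} (2015), 383--413.

\bibitem{McGrath} O. McGrath, \emph{A variation of the prime $k$-tuples conjecture with applications to quantum limits}, Math. Ann. \textbf{384} (2022).

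\bibitem{Merikoski} J. Merikoski, \emph{Limit points of normalized prime gaps}, J. Lond. Math. Soc. \textbf{102} (2020), 99--124.

\bibitem{MRR} J. Moreira, F. K. Richter, and D. Robertson, \emph{A proof of a sumset conjecture of Erd\H{o}s}, Ann. of Math. \textbf{189} (2019), 605--652.

\bibitem{Polymath} D. H. J. Polymath, \emph{Variants of the Selberg sieve, and bounded intervals containing many primes}, Res. Math. Sci. \textbf{1} (2014), Art. 12.

\bibitem{Ruzsa} I. Z. Ruzsa, \emph{Additive decomposition of signed primes}, arXiv:2204.14013.

\bibitem{SS} W. Sawin and M. Shusterman, \emph{On the Chowla and twin primes conjectures over $\mathbb F_q[T]$}, Ann. of Math. \textbf{196} (2022), 457--506.

\bibitem{TZ} T. Tao and T. Ziegler, \emph{Infinite partial sumsets in the primes}, J. Anal. Math. \textbf{151} (2023), 375--389; arXiv:2301.10303.

\bibitem{Weil} A. Weil, \emph{On some exponential sums}, Proc. Nat. Acad. Sci. U.S.A. \textbf{34} (1948), 204--207.

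\end{thebibliography}

\end{document}
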